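\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\MI}{I}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\View}{View}
\newcommand{\alarm}{\text{\textsc{Alarm}}}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bi}{{\bar\imath}}

\title{Zero Information Complexity is Undecidable\\ in the Message Passing Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the message-passing model, $k$ players compute a function of their inputs by communicating over private channels. If fewer than half of them collude, every function can be computed without revealing anything beyond its value. Against larger coalitions some functions force a leak, and the problem of saying which ones dates from the late 1980s. For two players, and for Boolean functions, the answer is a criterion that can be checked from the table of the function.

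In this paper we prove that there is no such criterion in general. For every fixed $k\ge 6$, it is undecidable whether a finite deterministic function can be computed with arbitrarily small leakage to every coalition, that is, whether its information complexity is zero. We show that privacy can force the players to schedule their messages according to an order on a product of two groups, and then reduce from the word problem for solvable groups. As a corollary, nonzero information complexity has no computable lower bound in terms of the size of the table.
\end{abstract}

\section{Introduction}

A basic question about a distributed computation is how much its participants have to tell each other. Suppose that $k$ players, connected by private channels, wish to compute $f(x_1,\ldots,x_k)$. They all follow the protocol, but up to $t$ of them may afterwards pool what they have seen. If $t<k/2$, every function has a protocol in which such a coalition learns only what follows from its own inputs and the output~\cite{BGW,CCD}. If $t\ge k/2$, this already fails for the AND of $k$ bits.

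When they introduced information complexity to the message-passing model, Braverman, Ellen, Oshman, Pitassi and Vaikuntanathan~\cite{BEOPV} asked how much information must be revealed in the second regime. Let $\IC^t_\delta(f)$ denote this amount. It is the infimum, over all protocols with error at most $\delta$, of the largest amount of information that a coalition of at most $t$ players gains beyond its inputs and the output. The first thing a theory of this quantity should tell us is when it vanishes. This is also the classical problem of characterizing the \emph{statistically $t$-private} functions, those that can be computed with arbitrarily small error and leakage.

Our main theorem is that this problem has no algorithmic solution.

\begin{theorem}\label{thm:main}
Fix $k\ge6$, a threshold $t$ with $k-2\lfloor k/6\rfloor\le t<k$, and $0\le\delta<1/2$. No algorithm, given the table of a function $f:X_1\times\cdots\times X_k\to Y$ on finite sets, decides whether $\IC^t_\delta(f)=0$. The set of functions with $\IC^t_\delta(f)=0$ is not even recursively enumerable. The same holds for the set of statistically $t$-private functions.
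\end{theorem}

The functions are total and deterministic, and all players receive the same output. The range of $t$ includes privacy against all coalitions, $t=k-1$. The theorem also rules out any characterization by finite, checkable certificates of privacy. We obtain two further consequences, for the same $k$ and $t$ and for rational $\delta<1/2$.

\begin{corollary}\label{cor:gap}
There is no computable $g:\mathbb{N}\to\mathbb{Q}_{>0}$ such that every function $f$ with a domain of size $N$ has either $\IC^t_\delta(f)=0$ or $\IC^t_\delta(f)\ge g(N)$.
\end{corollary}

\begin{corollary}\label{cor:inf}
There is a function $f$ with $\IC^t_\delta(f)=0$ for which every protocol with error at most $\delta$ has positive information cost.
\end{corollary}

\paragraph{Information complexity and privacy.}
For two players the picture is very different. Kushilevitz~\cite{Kus} and Beaver~\cite{Bea} showed that a function is perfectly private exactly when its matrix can be recursively split into monochromatic blocks, by row and column partitions that never separate equal entries. The same condition characterizes statistical privacy~\cite{MPR,KMR}. Thus for two players the vanishing of information complexity is decidable, and an infimum of zero is always attained. Braverman and Schneider~\cite{BS} showed moreover that two-player information complexity can be approximated to any precision.

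As is usual for information complexity, we put no bound on the number of rounds. This matters: the private functions we construct need a number of rounds that grows as the leakage shrinks (Theorem~\ref{thm:rounds}). Our results do not address perfect privacy, or the variant in which the leakage must be negligible in the number of rounds. They do not exclude an algorithm that approximates $\IC^t_\delta$ additively, and they do not cover $3\le k\le5$ or thresholds between $k/2$ and $2k/3$.

\paragraph{The characterization problem and its history.}
Chor and Kushilevitz~\cite{CK} proved that a Boolean function is private against half of the players only if it is an XOR of functions of the individual inputs, and that it is then private against every coalition. Kreitz~\cite{Kre} found a characterization for functions with three values. With larger ranges, every threshold can occur~\cite{CGK}. Chor and Ishai~\cite{CI} showed that the standard method for proving impossibility, which merges the players into a smaller number of groups, is incomplete.

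Agarwal, Anand and Prabhakaran~\cite{AAP} observed that the general problem had seen little progress since then. For functions whose output goes to a single aggregator, they gave a necessary algebraic condition and a slightly stronger sufficient one. Halevi, Ishai, Kushilevitz and Rabin~\cite{HIKR} studied the weaker guarantees that remain achievable against a majority. More recently, Bitansky, Erabelli, Garg and Ishai~\cite{BEGI} showed that statistical security is unexpectedly powerful in the non-interactive shuffle model.

\paragraph{Connection to combinatorial group theory.}
We use Kharlampovich's finitely presented solvable group with an undecidable word problem~\cite{Kha}. We encode its relations in a product of two free groups by Mihailova's construction~\cite{Mih}. The intermediate problem we reach is a form of the identity correspondence problem of Bell and Potapov~\cite{BP}, with an extra promise that we need in order to build protocols. The plan of turning the amenability of Kharlampovich's group into strategies of arbitrarily small error comes from Slofstra's work on nonlocal games~\cite{Slo}. Hiding an event at a random time is familiar from randomized coordinated attack~\cite{VL} and partial fairness~\cite{GK}, and our stopping times are in the spirit of the frontier arguments of~\cite{MPR}. What is new here is a deterministic function whose privacy requirements express such a group-theoretic problem.

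\paragraph{Organization of the paper.}
Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelim} gives the definitions, including a family of six-player problems called $\alarm$. Section~\ref{sec:upper} gives a sufficient condition for $\alarm$ to be private, and Section~\ref{sec:lower} gives an obstruction. Section~\ref{sec:word} reduces the word problem to telling the two apart. Section~\ref{sec:final} derives the results stated above.

\section{Overview: Why is Privacy Hard to Decide?}\label{sec:overview}

\paragraph{Forcing an order.}
Consider a center and two sentries, each of whom holds an alarm bit. The center knows which sentry has priority. If that sentry's alarm is on, the other sentry is \emph{vetoed}: it is told so, and its own alarm must stay secret from everyone else. Any alarm that is not vetoed must be reported.

A sentry cannot safely release its bit until it knows that it is not vetoed. The sentry without priority can know this only after the other has released its bit. So in a private protocol the two sentries learn that they are safe in the order of priority, even in executions where neither has an alarm.

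\paragraph{Hiding the order.}
Now let the center's input be an edge of a bipartite graph, oriented to indicate priority, and let each sentry learn only one endpoint. The time at which a sentry learns that it is safe should then depend only on its endpoint. Time must also increase along every edge. If the graph is a directed cycle, these demands cannot be met exactly.

They can be met approximately. The center unrolls the cycle into a long path, lifts its edge to a random position, and uses positions as times. Each sentry sees a nearly uniform position, whichever of the two edges at its endpoint the center holds. In general, it is enough to have a covering graph with no directed cycles that has finite pieces with small boundary. Amenable groups supply such pieces.

\paragraph{Making two graphs commute.}
With a single graph this trick always works, since we can let time increase by one along every edge. To get an obstruction we use two copies of the three players, a left half and a right half. Each center holds an edge, and priority depends on the pair of edges. When there is no alarm, the two halves must learn nothing about each other's edges.

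Once the messages between the halves are fixed, each half can be resampled independently of the other. Hence changes on the left commute with changes on the right. Suppose that a directed closed walk in the product of the two graphs retraces its steps on the left and also on the right. Following it, we can return to the \emph{very execution} from which we started, with time increasing at each step. This is impossible. The existence of such a walk is a question about a product of two free groups, and there we can encode the word problem.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Boldface letters denote random inputs, and $\TV$ denotes total variation distance. For a set $A$ of players, $x_A$ denotes their inputs and $x_{-A}$ the remaining inputs. For $i\in\{1,2\}$ we write $\bi=3-i$.

\paragraph{Model of computation.}
We use the synchronous model that is standard in secure computation. A protocol runs for a finite number of rounds. Each player has private coins, drawn uniformly from a finite set. In each round, each player sends every other player a message, possibly empty, which depends on its input, its coins and the messages it received in earlier rounds. Its \emph{view} consists of its input, its coins and the messages it received in each round, and its output is a function of its view. We write $\View_A(x)$ for the joint view of $A$ on input $x$.

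A \emph{problem} is a tuple $f=(f_1,\ldots,f_k)$ of functions on $X=X_1\times\cdots\times X_k$, where player $i$ must output $f_i(x)$. A single function is the case in which all $f_i$ coincide. A protocol has \emph{error at most $\delta$} if, on every input, all outputs are correct with probability at least $1-\delta$.

\paragraph{Privacy and information cost.}
\begin{definition}
A protocol is \emph{$\eps$-private against $A$} if $\TV(\View_A(x),\View_A(y))\le\eps$ whenever $x_A=y_A$ and $f_A(x)=f_A(y)$. A problem is \emph{statistically $t$-private} if for every $\eps>0$ it has a protocol with error at most $\eps$ that is $\eps$-private against every $A$ with $|A|\le t$.
\end{definition}

\begin{definition}
Let $\mathbf{X}$ be uniform on $X$. The \emph{information cost} of a protocol is
\[
\max_{|A|\le t}\ \MI\big(\mathbf{X}_{-A};\View_A(\mathbf{X})\mid \mathbf{X}_A,f_A(\mathbf{X})\big),
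\]
and $\IC^t_\delta(f)$ is its infimum over the protocols for $f$ with error at most $\delta$.
\end{definition}

\begin{lemma}\label{lem:ic}
Let $N=|X|$, and measure information in nats. A protocol with information cost $\gamma$ is $\sqrt{2N\gamma}$-private against every $A$ with $|A|\le t$. A protocol that is $\eps$-private against all these sets has information cost at most $\eps N\ln N$.
\end{lemma}
\begin{proof}
Fix $A$ and group the inputs into classes according to $(x_A,f_A(x))$. The mutual information is the average over $x$ of the divergence of $\View_A(x)$ from the average view of its class. Each divergence is thus at most $N\gamma$, and Pinsker's inequality gives the first claim.

For the second, the view distributions in a class have a common part of mass at least $1-N\eps$. So the view can be generated by tossing a coin independent of the input, which with probability at least $1-N\eps$ selects a sample from the common part. In the remaining case the view reveals at most $\ln N$ nats.
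\end{proof}

\paragraph{Groups.}
We rely on two published results.

\begin{fact}[Kharlampovich~\cite{Kha}]\label{fact:kha}
There is a finitely presented solvable group $\Gamma$ for which no algorithm decides whether a given word in the generators equals $1$.
\end{fact}

\begin{fact}[Solvable groups are amenable; F{\o}lner~\cite{Fol}]\label{fact:folner}
If $\Lambda$ is solvable, $B\subseteq\Lambda$ is finite and $\eps>0$, there is a finite nonempty $\Phi\subseteq\Lambda$ with $|\Phi b\,\triangle\,\Phi|\le\eps|\Phi|$ for all $b\in B$.
\end{fact}

\paragraph{Priority graphs.}
Let $G=(V_1\cup V_2,E)$ be a finite, connected, simple bipartite graph. The endpoint of an edge $e$ in $V_i$ is denoted by $e_i$. A \emph{priority table} is a map $c:E\times E\to\{0,1,2\}$. It defines a directed graph $D$ on $(V_1\times V_1)\cup(V_2\times V_2)$, which has an arc
\[
(e_i,e'_i)\longrightarrow(e_\bi,e'_\bi)\qquad\text{whenever } c(e,e')=i\ne0 .
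\]
We identify this arc with the pair $(e,e')$. Closed walks in $D$ are always directed and nonempty. Such a walk projects to two closed walks in $G$. It is \emph{contractible} if both projections lift to closed walks in the universal covering tree of $G$.

A \emph{labeling} is a map $\phi$ from $E$ to a group $\Lambda$. The label of a walk in $G$ is the product, in order, of $\phi(e)$ for each step from $V_1$ to $V_2$ and $\phi(e)^{-1}$ for each step from $V_2$ to $V_1$. The label of a walk in $D$ is the pair of labels of its projections.

\paragraph{Problem statement.}
The problem $\alarm_{G,c}$ has six players. The \emph{left half} consists of a center $C$ and sentries $P_1,P_2$, and the \emph{right half} consists of $C',P'_1,P'_2$. We call $S_i=\{P_i,P'_i\}$ the $i$-th \emph{post}.

The centers $C$ and $C'$ hold edges $e$ and $e'$ of $G$. Player $P_i$ holds an alarm bit $s_i$, and $P'_i$ has no input. Define the \emph{veto} and \emph{report} bits by
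\[
\kappa_i=1\iff \big(c(e,e')=\bi\ \text{ and }\ s_\bi=1\big),\qquad\qquad \rho_i=s_i(1-\kappa_i).
\]
The outputs are as follows.
\begin{itemize}
\item $C$ and $C'$ output $(\rho_1,\rho_2)$, and also $(e,e')$ if $\rho_1=1$ or $\rho_2=1$.
\item $P_i$ outputs $(e_i,\kappa_i)$, and also $e'_i$ if $s_i=1$ or $\kappa_i=1$.
\item $P'_i$ outputs $(e'_i,s_i)$.
\end{itemize}
The following fact is immediate from the definition.

\begin{fact}\label{fact:pairs}
Let $i\in\{1,2\}$.
\begin{enumerate}
\item[(a)] If $s_1=s_2=0$, replacing $e$ by an edge with the same endpoint in $V_i$ changes no input or output outside $\{C,P_\bi\}$. The same holds for $e'$ and $\{C',P'_\bi\}$.
\item[(b)] If $c(e,e')=\bi$ and $s_\bi=1$, flipping $s_i$ changes no input or output outside $S_i$.
\end{enumerate}
\end{fact}

We call the complements of the six pairs of players named in Fact~\ref{fact:pairs} the \emph{critical coalitions}. Each has four members.

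\section{A Private Protocol for Alarm}\label{sec:upper}

Suppose that $\phi:E\to\Lambda$ is a labeling in a solvable group, and that no closed walk in $D$ has label $(1,1)$. We use $\phi$ to unroll $D$ into a schedule.

Fix $\eps>0$. By Fact~\ref{fact:folner}, choose $\Phi$ with $|\Phi\phi(e)\,\triangle\,\Phi|\le(\eps/2)|\Phi|$ for every $e\in E$. A \emph{lift} of $e$ is a pair
\[
\tilde e_1=(e_1,\lambda),\qquad \tilde e_2=(e_2,\lambda\phi(e)),\qquad\text{where }\lambda\in\Phi .
\]
Let $\Omega$ be the finite set of lifted endpoints that arise in this way. Form a directed graph on $\Omega\times\Omega$ with an arc $(\tilde e_i,\tilde e'_i)\to(\tilde e_\bi,\tilde e'_\bi)$ for all lifts of all pairs with $c(e,e')=i\neq0$. Along such an arc, the two group coordinates are multiplied on the right by the label of the corresponding arc of $D$. A directed cycle would therefore give a closed walk in $D$ with label $(1,1)$. So the graph is acyclic, and we can fix a map $\theta:\Omega\times\Omega\to\{1,\ldots,|\Omega|^2\}$ that strictly increases along its arcs.

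The protocol runs for $3|\Omega|^2+2$ rounds. We write $\theta_i=\theta(\tilde e_i,\tilde e'_i)$, and all messages not mentioned are empty.
\begin{enumerate}
\item Each center chooses a uniformly random lift of its edge. In round 1, $C$ sends $\tilde e_i$ to $P_i$, $C'$ sends $\tilde e'_i$ to $P'_i$, and $P_i$ sends $s_i$ to $P'_i$.
\item In round 2, if $s_i=1$, then $P'_i$ sends $\tilde e'_i$ to $P_i$, who can now compute $\theta_i$.
\item In round $3\theta_i+1$, if $s_i=1$ and $P_i$ has received no veto, then $P_i$ sends a report to both centers. In the round after a report, the centers exchange their lifts.
\item If $C$ has received a report from $P_i$ and $c(e,e')=i$, then in round $3\theta_\bi$ it sends $P_\bi$ a veto, which contains $\tilde e'_\bi$.
\end{enumerate}

\begin{theorem}\label{thm:upper}
Suppose that for some labeling in a solvable group no closed walk in $D$ has label $(1,1)$. Then for every $\eps>0$, $\alarm_{G,c}$ has a zero-error protocol that is $\eps$-private against every coalition.
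\end{theorem}
\begin{proof}
We begin with correctness. If $c(e,e')=0$, no veto is sent. If $c(e,e')=i$, then $P_i$ is never vetoed, and $3\theta_i+2<3\theta_\bi$. So if $P_i$ reports, $C$ learns both lifts in time to send the veto, and the veto arrives before $P_\bi$ would report. Hence $P_i$ is vetoed exactly when $\kappa_i=1$ and reports exactly when $\rho_i=1$. Every player can read its output from its view.

For privacy, note that a player sees a lifted endpoint exactly when the underlying endpoint is listed in its input or output. Its view is determined by its input, its output and the lifted endpoints it sees. This includes the timing of messages. A sentry that receives a veto sees both arguments of the relevant value of $\theta$, and a center that receives a report sees both lifts.

Fix a coalition $A$, and two inputs on which $A$ has the same inputs and outputs. On both inputs, $A$ sees $\tilde e_i$ for the same set $I\subseteq\{1,2\}$ of indices, and the endpoints $e_i$ with $i\in I$ are the same. We compare the two distributions of $(\tilde e_i)_{i\in I}$.

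If $I$ is empty or equals $\{1\}$, they are identical. If $I=\{1,2\}$, then $e$ is the same in both inputs because $G$ is simple, and again they are identical. If $I=\{2\}$, the group coordinate is in each case uniform on a set of the form $\Phi\phi(e)$, and so is within $\eps/4$ of uniform on $\Phi$. In all cases the distance is at most $\eps/2$. The same holds for the lift of $e'$, which is independent of the lift of $e$. Therefore the views of $A$ are within $\eps$.
\end{proof}

\section{The Cost of a Contractible Walk}\label{sec:lower}

We now show that a contractible closed walk forces leakage, however many rounds are used. Throughout this section, $0<\eps<1$, and $\Pi$ is an $r$-round protocol for $\alarm_{G,c}$ that has error at most $\eps$ and is $\eps$-private against the critical coalitions.

Let $\alpha_1,\ldots,\alpha_n$ be the arcs of a closed walk in $D$, with indices modulo $n$. Let $h_j\in\{1,2\}$ be such that $\alpha_j$ ends in $V_{h_j}\times V_{h_j}$, and put $H_j=S_{h_j}$. The posts $H_j$ alternate between $S_1$ and $S_2$. Post $H_j$ lacks priority on $\alpha_j$ and has priority on $\alpha_{j+1}$. We consider three inputs in which the centers hold the pair $\alpha_j$:
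\begin{center}
\begin{tabular}{ll}
$x^j$: & neither alarm is on;\\
$y^j$: & only the alarm of the post with priority, $H_{j-1}$, is on;\\
$z^j$: & both alarms are on.
\end{tabular}
\end{center}

\subsection{Structural Properties of Protocols}

We need the usual rectangle property (see~\cite{BJKS,BEOPV}), in a form that keeps track of rounds. For a set $S$ of players, let $T_\ell$ be the \emph{cut transcript}, consisting of all messages between $S$ and its complement in the first $\ell$ rounds. The view of either side determines it.

\begin{lemma}[Rectangularity]\label{lem:rect}
There are functions $p$ and $q$, equal to $1$ on the empty transcript, such that on input $x$ we have $\Pr[T_\ell=T]=p(x_S,T)\,q(x_{-S},T)$. Moreover:
\begin{enumerate}
\item[(a)] The probability of an $\ell$-round view of $S$ with cut transcript $T$ is $q(x_{-S},T)$ times a factor that does not depend on $x_{-S}$. The symmetric statement holds for the complement and $p$.
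\item[(b)] Given $T_r$, the views of the two sides are independent, and the conditional distribution of each depends only on the input of that side.
\item[(c)] The value $p(x_S,T_\ell)$ depends only on $T_{\ell-1}$ and the messages $M_\ell$ that $S$ sends across the cut in round $\ell$. The probability of the pair $(T_{\ell-1},M_\ell)$ is $p(x_S,T_\ell)\,q(x_{-S},T_{\ell-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p(x_S,T)$ be the probability, over the coins of $S$, that the players in $S$ send the outgoing messages of $T$ when they are fed its incoming messages. Define $q$ in the same way for the complement. By induction on rounds, the cut transcript is $T$ exactly when both events occur. The two events concern independent coins, and the view of each side is determined by its input, its coins and $T$. This gives the product formula, (a) and (b). Part (c) follows in the same way, since messages sent in round $\ell$ do not depend on those received in round $\ell$.
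\end{proof}

\subsection{Step I: ordering the two posts}

We first define the time $\tau_j$ at which $H_j$ becomes confident that it is not vetoed, and show that priority orders these times.

\begin{lemma}\label{lem:order}
There are functions $\tau_j$ of the view of $H_j$, with values in $\{1,\ldots,r\}\cup\{\infty\}$, such that for every $j$,
\[
\Pr_{x^{j+1}}[\tau_j<\tau_{j+1}]\ge1-6\sqrt\eps .
\]
\end{lemma}
\begin{proof}
Fix $j$ and apply Lemma~\ref{lem:rect} with $S=H_j$. The input of $S$ is a single alarm bit, and we write $p_0,p_1$ for the two corresponding functions of the transcript. The inputs $y^j$ and $z^j$ agree outside $S$, and so do $x^{j+1}$ and $y^{j+1}$. Write $q$ and $q^+$ for the functions that these two pairs give. The cut transcript then has the following distributions:
\begin{center}
\begin{tabular}{ll}
on $y^j$: $\ p_0\,q$, \qquad\qquad & on $z^j$: $\ p_1\,q$,\\[2pt]
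on $x^{j+1}$: $\ p_0\,q^+$, & on $y^{j+1}$: $\ p_1\,q^+$.
\end{tabular}
\end{center}
Put $\eta=\sqrt\eps$ and define
\[
\tau_j=\min\{\ell: q(T_\ell)<\eta\, q^+(T_\ell)\},\qquad
\beta=\min\{\ell: p_1(T_\ell)<p_0(T_\ell)/2\},
\]
where the minimum of the empty set is $\infty$. Summing over the transcripts at which $\tau_j$ is reached gives
\begin{equation}\label{eq:tau}
\Pr_{y^j}[\tau_j<\infty]\le\eta\Pr_{x^{j+1}}[\tau_j<\infty]\le\eta .
\end{equation}
This holds for every $j$. Similarly, $\Pr_{z^j}[\beta<\infty]\le\frac12\Pr_{y^j}[\beta<\infty]$. By Fact~\ref{fact:pairs}(b) and privacy, these last two probabilities differ by at most $\eps$, so
\begin{equation}\label{eq:beta}
\Pr_{y^j}[\beta<\infty]\le2\eps .
\end{equation}
We now bound the probabilities of three events on input $x^{j+1}$.

\emph{The event $\tau_j=\infty$.} The correct veto bit of $S$ is $0$ on $x^{j+1}$ and $1$ on $y^j$. By Lemma~\ref{lem:rect}(a), a view of $S$ with $\tau_j=\infty$ is at most $1/\eta$ times as likely on $x^{j+1}$ as on $y^j$. Splitting according to the veto bit that is output,
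\[
\Pr_{x^{j+1}}[\tau_j=\infty]\le\eps+\eps/\eta\le2\eta .
\]

\emph{The event $\beta\le\tau_j<\infty$.} By Lemma~\ref{lem:rect}(c), the event that $\beta=\ell$ and $\tau_j\ge\ell$ is determined by $(T_{\ell-1},M_\ell)$. On this event $q(T_{\ell-1})\ge\eta\,q^+(T_{\ell-1})$, so it is at most $1/\eta$ times as likely on $x^{j+1}$ as on $y^j$. Summing over $\ell$ and using~\eqref{eq:beta},
\[
\Pr_{x^{j+1}}[\beta\le\tau_j<\infty]\le2\eps/\eta=2\eta .
\]

\emph{The event $\tau_{j+1}<\beta$.} Post $H_{j+1}$ lies in the complement of $S$. So the event that $\tau_{j+1}=\ell$ and $\beta>\ell$ is determined by the $\ell$-round view of that complement. On this event $p_1(T_\ell)\ge p_0(T_\ell)/2$, so by Lemma~\ref{lem:rect}(a) it is at most twice as likely on $x^{j+1}$ as on $y^{j+1}$. Summing over $\ell$ and using~\eqref{eq:tau} for $j+1$,
\[
\Pr_{x^{j+1}}[\tau_{j+1}<\beta]\le2\Pr_{y^{j+1}}[\tau_{j+1}<\infty]\le2\eta .
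\]

If none of the three events occurs, then $\tau_j<\beta\le\tau_{j+1}$.
\end{proof}

This already shows that any closed walk, contractible or not, makes privacy expensive in rounds.

\begin{theorem}\label{thm:rounds}
If $D$ has a closed walk, then $\eps\ge1/(64(r+1)^2)$.
\end{theorem}
\begin{proof}
Let $\bar\tau_j=\min(\tau_j,r+1)$. By Lemma~\ref{lem:order}, $\mathbb{E}_{x^{j+1}}[\bar\tau_{j+1}-\bar\tau_j]\ge1-6\sqrt\eps\,(r+1)$. Two applications of Fact~\ref{fact:pairs}(a) show that the views of $H_j$ on $x^j$ and $x^{j+1}$ are within $2\eps$. Hence $\mathbb{E}_{x^{j+1}}[\bar\tau_j]\ge\mathbb{E}_{x^j}[\bar\tau_j]-2\eps r$. Summing over $j$ gives $1\le6\sqrt\eps\,(r+1)+2\eps r\le8\sqrt\eps\,(r+1)$.
\end{proof}

\subsection{Step II: closing the walk}

For a contractible walk we can compare the times themselves, and not only their expectations. This removes the dependence on $r$.

\begin{lemma}\label{lem:couple}
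Suppose that the walk is contractible. There are jointly distributed $W_1,\ldots,W_n$, each a tuple of six views, with the following properties.
\begin{enumerate}
\item[(a)] The distribution of $W_j$ is within $2n\eps$ of that of the views on input $x^j$.
\item[(b)] With probability at least $1-4n^2\eps$, for every $j$ the post $H_j$ has the same view in $W_j$ and $W_{j+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
All inputs in this proof have both alarms off. Let $U$ be the full cut transcript between the left and right halves, and let $\mu_{e,e'}$ be its distribution when the centers hold $(e,e')$. By Lemma~\ref{lem:rect}(b), an execution can be generated by drawing $U\sim\mu_{e,e'}$ and then, independently, the views of the two halves from distributions $K_e(\cdot\mid U)$ and $K'_{e'}(\cdot\mid U)$. Where these are undefined, we choose them arbitrarily. Let $K^i_e$ be the marginal of $K_e$ on the view of $P_i$.

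Write $\alpha_j=(e^j,e'^j)$ and $\mu=\mu_{e^1,e'^1}$. Replacing one center's edge by an adjacent edge changes the distribution of $U$ by at most $\eps$. This follows from Fact~\ref{fact:pairs}(a), since the critical coalition in question contains an entire half. Therefore, for all $j$,
\begin{equation}\label{eq:mu}
\TV(\mu,\mu_{e^j,e'^1})\le(n-1)\eps,\qquad \TV(\mu,\mu_{e^j,e'^j})\le2n\eps .
\end{equation}
Let $e$ and $d$ be two of the edges $e^j$ that have the same endpoint in $V_i$. The pair consisting of $U$ and the view of $P_i$ is determined by the view of the complement of $\{C,P_\bi\}$. Its distributions on $(e,e'^1)$ and $(d,e'^1)$ are thus within $\eps$. Using~\eqref{eq:mu} twice to replace the distribution of $U$ by $\mu$, we get
\begin{equation}\label{eq:link}
\mathbb{E}_{U\sim\mu}\ \TV\big(K^i_e(\cdot\mid U),K^i_d(\cdot\mid U)\big)\le2n\eps .
\end{equation}

Lift the left projection of the walk to a closed walk in the universal covering tree. The lifted edges form a tree $\mathcal{T}$ with at most $n$ edges. Order them so that each edge after the first has exactly one endpoint in common with the union of the earlier edges.

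Draw $U\sim\mu$. Given $U$, we assign to each edge of $\mathcal{T}$ a view of the left half, with distribution $K_e(\cdot\mid U)$ if the edge lies over $e$. The first edge is sampled directly. Each later edge meets an earlier edge at a vertex lying over some $V_i$. We sample its view of $P_i$ from an optimal coupling with the view of $P_i$ on that earlier edge, and then sample the remaining views from their conditional distribution.

By~\eqref{eq:link}, all these couplings succeed except with probability $2n^2\eps$. When they succeed, all edges of $\mathcal{T}$ at a vertex over $V_i$ carry the same view of $P_i$. Carry out the same construction for the right projection, with the same $U$ and independently given $U$.

Let $W_j$ consist of the left views on the $j$-th edge of the lifted left walk and the right views on the $j$-th edge of the lifted right walk. Given $U$, these have distribution $K_{e^j}\times K'_{e'^j}$, so (a) follows from~\eqref{eq:mu}. In each lifted walk, edges $j$ and $j+1$ share a vertex over $V_{h_j}$. This includes the case $j=n$, because the lifted walks are closed. This proves (b).
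\end{proof}

\begin{theorem}\label{thm:lower}
If $D$ has a contractible closed walk of length $n$, then no protocol for $\alarm_{G,c}$ has error at most $\eps$ and is $\eps$-private against the critical coalitions, for $\eps=1/(100n^2)$.
\end{theorem}
\begin{proof}
Suppose there is one. Take the functions $\tau_j$ of Lemma~\ref{lem:order}, extended arbitrarily to views of $H_j$ that cannot occur, and the tuples $W_j$ of Lemma~\ref{lem:couple}. Except with probability
\[
n(6\sqrt\eps+2n\eps)+4n^2\eps=0.66,
\]
we have $\tau_j(W_j)=\tau_j(W_{j+1})<\tau_{j+1}(W_{j+1})$ for every $j$. Going once around the walk gives $\tau_1(W_1)<\tau_1(W_1)$, a contradiction.
\end{proof}

\section{Reduction from the Word Problem}\label{sec:word}

Let $\Gamma=\langle \mathcal{A}\mid \mathcal{R}\rangle$ be the group of Fact~\ref{fact:kha}. Given a word $w$ over $\mathcal{A}$, we construct a priority graph that has a contractible closed walk if $w=1$, and satisfies the hypothesis of Theorem~\ref{thm:upper} if $w\neq1$. We first build a semigroup and then draw it in a product of graphs.

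\subsection{A semigroup of pairs}

Add four letters $a,b,y,z$. Let $F_0$ be the free group on $\mathcal{A}\cup\{a,b\}$, and let $F$ be the free group on $\mathcal{A}\cup\{a,b,y,z\}$. With $[u,v]=uvu^{-1}v^{-1}$, define
\[
w^*=[\,a,\ b\,w\,b^{-1}w^{-1}\,]\in F_0 .
\]
Let $\Delta\subseteq F_0\times F_0$ consist of the pairs $(u,u)$ for $u\in\mathcal{A}\cup\{a,b\}$, the pairs $(u,1)$ for $u\in\mathcal{R}$, and their inverses. These are Mihailova's generators. Since they cancel each other, they cannot serve directly as steps that advance time, so we attach a counter $z$ to them. Let $\Sigma_w\subseteq F\times F$ be the finite set of the following pairs:
\begin{enumerate}
\item[(i)] $(z^{-1},z^2)$;
\item[(ii)] $(uz,v)$ and $(z^2,v^{-1}z^{-1}v)$, for each $(u,v)\in\Delta$;
\item[(iii)] $(yz^{-1}y^{-1},1)$;
\item[(iv)] $(y^{-1},1)$;
\item[(v)] $(y\,(w^*)^{-1},1)$.
\end{enumerate}

\begin{lemma}\label{lem:trivial}
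If $w=1$ in $\Gamma$, then some nonempty product of elements of $\Sigma_w$ equals $(1,1)$.
\end{lemma}
\begin{proof}
The word $w$ lies in the normal closure of $\mathcal{R}$ in $F_0$, and hence so does $w^*$. Conjugating pairs $(u,1)$ with $u\in\mathcal{R}^{\pm1}$ by diagonal pairs, we can write $(w^*,1)=(u_1,v_1)\cdots(u_m,v_m)$ with all factors in $\Delta$. For $(u,v)\in\Delta$ and $d\ge0$,
\[
(z^{-1},z^2)^d\cdot(uz,v)\cdot(z^2,v^{-1}z^{-1}v)^{2d}=(z^{-d}\,u\,z^{4d+1},\ v).
\]
Apply this to $(u_j,v_j)$ with $d=d_{j-1}$, where $d_0=0$ and $d_j=4d_{j-1}+1$. The product telescopes, so $(w^*z^{d_m},1)$ is a product of elements of types (i) and (ii). Finally,
\[
(w^*z^{d_m},1)\cdot(y^{-1},1)\cdot(yz^{-1}y^{-1},1)^{d_m}\cdot(y\,(w^*)^{-1},1)=(1,1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:nontrivial}
If $w\neq1$ in $\Gamma$, there is a homomorphism $\psi$ from $F$ to a solvable group such that $\psi\times\psi$ maps no nonempty product of elements of $\Sigma_w$ to $(1,1)$.
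\end{lemma}
\begin{proof}
We first make $w^*$ central and of infinite order. Let $M$ be the group of finitely supported functions $\Gamma\to\Z$, with its standard inner product and standard basis $(\mathbf{1}_\gamma)_{\gamma\in\Gamma}$. Let $\mathcal{H}$ be the Heisenberg group on $M\times M\times\Z$, with product
\[
(\xi,\chi,h)(\xi',\chi',h')=(\xi+\xi',\ \chi+\chi',\ h+h'+\langle\xi,\chi'\rangle).
\]
The group $\Gamma$ acts on $\mathcal{H}$ by left translation of $\xi$ and $\chi$. The semidirect product $\hat\Gamma=\mathcal{H}\rtimes\Gamma$ is solvable. Its element $\zeta=(0,0,1)$ is central and has infinite order, and $[(\xi,0,0),(0,\chi,0)]=\zeta^{\langle\xi,\chi\rangle}$.

Map $F$ to $\hat\Gamma$ by sending each letter of $\mathcal{A}$ to itself in $\Gamma$, $a$ to $(\mathbf{1}_1,0,0)$, $b$ to $(0,\mathbf{1}_1,0)$, and $y,z$ to $1$. Then $bwb^{-1}w^{-1}$ maps to $(0,\mathbf{1}_1-\mathbf{1}_w,0)$. Since $w\ne1$, the word $w^*$ maps to $\zeta$.

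Next let $K=\langle y,z\mid yzy^{-1}=z^{-1}\rangle=\Z\rtimes\Z$, which is also solvable. Map $F$ to $K$ by keeping $y,z$ and sending the other letters to $1$. Let $\psi:F\to\hat\Gamma\times K$ combine the two maps.

Suppose that a product of elements of $\Sigma_w$ maps to $(1,1)$. In $\hat\Gamma\times\hat\Gamma$, every element of types (i)--(iv) maps to a diagonal pair, and type (v) maps to $(\zeta^{-1},1)$. If type (v) occurs $j$ times, the product maps to a pair of the form $(\gamma\zeta^{-j},\gamma)$, so $j=0$.

Now consider the images in $K\times K$. The exponent sum of $y$ in the first coordinate is minus the number of factors of type (iv), so there are none. Each remaining factor maps to $(z^{-1},z^2)$, $(z,1)$ or $(z^2,z^{-1})$. These lie in $\langle z\rangle\times\langle z\rangle\cong\Z^2$, and each has total exponent $1$. Hence the product is empty.
\end{proof}

\subsection{From pairs to priority graphs}

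\begin{theorem}\label{thm:reduction}
From $w$ one can compute a graph $G$ and a priority table $c$ such that $D$ has a closed walk and:
\begin{enumerate}
\item[(a)] if $w=1$ in $\Gamma$, then $D$ has a contractible closed walk;
\item[(b)] if $w\ne1$ in $\Gamma$, then for some labeling in a solvable group no closed walk in $D$ has label $(1,1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Start with a vertex $o\in V_1$. For each letter of $F$, attach to $o$ a $4$-cycle with three new vertices and a chosen direction. To \emph{spell} a word is to traverse the corresponding cycles in order, backwards for inverse letters.

For each $g=(u,v)\in\Sigma_w$, written as a pair of words with $u$ nonempty, let $L=4|u|$ and $L'=4|v|$. Attach to $o$ three new paths $A_g,B_g,B'_g$ of length $L+L'$. The resulting graph $G$ is connected, simple and bipartite, and spelling identifies $F$ with its fundamental group at $o$.

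For each $g$ we define a closed walk on pairs of vertices. Two tokens, left and right, start at $o$ and move simultaneously, in four phases.
\begin{enumerate}
\item The left token spells $u$, while the right token walks $L$ steps out along $B_g$.
\item The right token returns to $o$, while the left token walks $L$ steps out along $A_g$.
\item The right token spells $v$, while the left token walks $L'$ further steps along $A_g$.
\item The left token returns to $o$, while the right token walks $(L+L')/2$ steps out along $B'_g$ and back.
\end{enumerate}
The two tokens are always on the same side of $G$, and their walks represent $u$ and $v$ in the fundamental group.

Apart from its start and end at $(o,o)$, each position of this walk determines both $g$ and the time. In phase 1 the left token is on the $4$-cycles, and the position of the right token on $B_g$ gives $g$ and the time. In the other phases the left token is on $A_g\setminus\{o\}$. Its position gives $g$, and gives the time once we know whether it is returning. It is returning exactly when the right token is on $B'_g\setminus\{o\}$.

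These walks are therefore simple directed cycles of length greater than two that meet only at $(o,o)$. In particular, no pair of edges is traversed in both directions. Set $c(e,e')=i$ if some step moves the tokens from $V_i$ along $e$ and $e'$, and set $c(e,e')=0$ otherwise. The arcs of $D$ are exactly the steps of these cycles. Up to the choice of starting point, the closed walks in $D$ are their nonempty concatenations.

If $w=1$, concatenate the cycles according to the product in Lemma~\ref{lem:trivial}. Both projections are trivial in the fundamental group, so the walk is contractible.

If $w\neq1$, take $\psi$ from Lemma~\ref{lem:nontrivial}. Label the first edge of the $4$-cycle of each letter by the image of that letter under $\psi$, and label all other edges by $1$. The cycle of $(u,v)$ then has label $(\psi(u),\psi(v))$, so no concatenation has label $(1,1)$. Changing the starting point only conjugates the label.
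\end{proof}

\section{Undecidability of Zero Information Complexity}\label{sec:final}

It remains to pass from six players with separate outputs to $k$ players with a common output. Fix $k$, $t$ and $\delta$ as in Theorem~\ref{thm:main}. Given $w$, let $(G,c)$ be as in Theorem~\ref{thm:reduction}. Encode the six outputs of $\alarm_{G,c}$ as elements $o_1(x),\ldots,o_6(x)$ of a finite cyclic group. Give the $j$-th player an additional input $m_j$ in that group, add $k-6$ players with no input, and define
\[
f_w(x,m)=\big(o_1(x)+m_1,\ \ldots,\ o_6(x)+m_6\big).
\]
The table of $f_w$ is computable from $w$.

\begin{lemma}\label{lem:common}
\begin{enumerate}
\item[(a)] If $\alarm_{G,c}$ has a zero-error protocol that is $\eps$-private against every coalition, then so does $f_w$.
\item[(b)] Suppose that $f_w$ has an $r$-round protocol with error at most $\delta$ that is $\eps$-private against all coalitions of size at most $t$. Then for every $d\ge1$, $\alarm_{G,c}$ has an $r$-round protocol with error at most $\exp(-2d(1/2-\delta)^2)$ that is $d\eps$-private against the critical coalitions.
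\end{enumerate}
\end{lemma}
\begin{proof}
For (a), run the given protocol and let the $j$-th player send $o_j+m_j$ to everyone. If two inputs agree on a coalition and have the same value of $f_w$, they give the coalition the same outputs in $\alarm_{G,c}$ and the same final messages.

For (b), divide the $k$ players into six groups of size at least $\lfloor k/6\rfloor$, with one original player in each. Each original player simulates its group, chooses $m_j$ uniformly at random, and subtracts it from the $j$-th coordinate of the result. A critical coalition $A$ simulates at most $k-2\lfloor k/6\rfloor\le t$ players.

Let $x$ and $x'$ give $A$ the same inputs and outputs. Couple the pads by $m'_j=m_j+o_j(x)-o_j(x')$. Then $(x,m)$ and $(x',m')$ agree on the players simulated by $A$ and have the same value of $f_w$. So the views of $A$ are within $\eps$. Now run $d$ independent copies in parallel, and let each player output its most frequent result. The privacy errors add, and Hoeffding's inequality bounds the probability of error.
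\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $w\ne1$. By Theorems~\ref{thm:reduction}(b) and~\ref{thm:upper} and Lemma~\ref{lem:common}(a), for every $\eps>0$ the function $f_w$ has a zero-error protocol that is $\eps$-private against every coalition. So $f_w$ is statistically $t$-private, and $\IC^t_\delta(f_w)=0$ by Lemma~\ref{lem:ic}.

Suppose that $w=1$. Then $D$ has a contractible closed walk, say of length $n$. Let $\eps_0=1/(100n^2)$, and choose $d$ with $\exp(-2d(1/2-\delta)^2)\le\eps_0$. By Lemma~\ref{lem:common}(b) and Theorem~\ref{thm:lower}, no protocol for $f_w$ with error at most $\delta$ is $(\eps_0/d)$-private against all coalitions of size at most $t$. By Lemma~\ref{lem:ic}, $\IC^t_\delta(f_w)>0$. Applying this with $\delta=1/3$ shows that $f_w$ is not statistically $t$-private.

Both properties therefore hold exactly when $w\neq1$. The words equal to $1$ in $\Gamma$ form a recursively enumerable set that is not decidable, so its complement is not recursively enumerable.
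\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Suppose that such a $g$ exists. Then $\IC^t_\delta(f)=0$ exactly when some protocol with error at most $\delta$ has information cost less than $g(N)$. Protocols are finite objects whose error can be computed exactly and whose information cost can be computed to any precision. Searching through them would enumerate the functions with $\IC^t_\delta(f)=0$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inf}]
Take any $w\ne1$, so that $\IC^t_\delta(f_w)=0$. A protocol with information cost $0$ would be $0$-private by Lemma~\ref{lem:ic}. By Lemma~\ref{lem:common}(b), $\alarm_{G,c}$ would then have protocols that are $0$-private against the critical coalitions, with a fixed number of rounds and arbitrarily small error. Since $D$ has a closed walk, this contradicts Theorem~\ref{thm:rounds}.
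\end{proof}

\end{document}
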